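\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\tw}{\mathbin{\widetilde\times}}

\title{Einstein metrics of negative scalar curvature\\ on high-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the standard sphere $S^n$ carries infinitely many pairwise non-homothetic Einstein metrics of negative scalar curvature whenever $n\geq 9$ is divisible by three. To do so, we exhibit $S^n$ as a modification of a manifold with corners that is locally a product of hyperbolic three-manifolds. The faces are closed up by families of Atiyah--Hitchin manifolds, and the remaining homology and the fundamental group are removed by surgeries modelled on the Riemannian Schwarzschild metric. Most of these surgeries take place along submanifolds of large dimension, where the negative mode of the Schwarzschild metric produces resonances. We avoid them by prescribing the complex lengths of finitely many geodesics in one hyperbolic factor.
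\end{abstract}

\textit{Keywords: Einstein metrics, spheres, gluing, Atiyah--Hitchin manifold, hyperbolic three-manifolds.}\\

\textit{MSC class: 53C25, 57K32}
\tableofcontents

\section{Introduction}

Besides the round metric, spheres carry many Einstein metrics of positive scalar curvature, for example those of \cite{Bo,BGK}. Whether a sphere can carry an Einstein metric of \emph{negative} scalar curvature is a long-standing question. It is the most basic case of the problem, raised in \cite[p.~19]{Be}, of whether a closed manifold determines the sign of its Einstein constants. Manifolds with Einstein metrics of both signs are known in dimensions $8,12,16,\dots$ \cite{CL,Ko,LL}, but these examples rest on K\"ahler--Einstein metrics, which spheres of dimension greater than two do not have. Nor can one impose a continuous symmetry, because of Bochner's theorem. On the other hand, there is no obstruction to negative Ricci curvature \cite{Lo}.\\

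Our objective is to answer the question in infinitely many dimensions, both odd and even.\\

\textbf{Theorem \ref{main}}: Let $n\geq9$ be divisible by three. Then the standard sphere $S^n$ carries metrics with $\Ric=-2g$ and arbitrarily large volume.\\

The earlier gluing constructions of closed negative Einstein manifolds closest to ours are the Dehn fillings of \cite{An,Ba} and the branched covers of \cite{FP}. They start from hyperbolic manifolds and produce aspherical ones. We start from products of hyperbolic three-manifolds, and insert Ricci-flat bubbles along short geodesics. Writing $n=3k+3$, the plan is as follows:

\begin{itemize}
\item In Section \ref{review} we set up a gluing lemma and collect what we need about the two bubbles and about hyperbolic three-manifolds.
\item In Section \ref{topology} we construct hyperbolic three-manifolds $N_m$ that bound homology balls $D_m$. We take a three-manifold $P$ whose boundary is divided into $k$ faces, form a flat bundle over $P$ with fibre $N_{m_1}\times\dots\times N_{m_k}$, and fill in the $c$-th factor over the $c$-th face. Theorem \ref{sphere} gives conditions under which surgeries over a link in $P$ turn the result into $S^n$. Its proof uses a Hochster-type splitting, as for polyhedral products \cite{BBCG}.
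\item In Section \ref{blocks} we realise each of these operations geometrically on a non-compact model. The use of the Atiyah--Hitchin manifold to resolve an involution that reverses a short circle goes back to Sen \cite{Sen}, and to Foscolo \cite{Fo} in the hyperk\"ahler case. Riemannian black holes occur as bubbles in recent constructions of positive Einstein four-manifolds \cite{Oz,Kerr}. Our surgeries are modelled on black branes, which have the instability of Gregory and Laflamme \cite{GL}. As in the theory of constant mean curvature tubes \cite{MMP}, one has to stay away from a set of resonant sizes.
\item In Section \ref{assembly} we find a hyperbolic $P$ in which all the models appear far from each other. For this we use long pseudo-Anosov necks and geometric limits, in the spirit of \cite{NS09,PS,BD}.
\end{itemize}

Dimensions not divisible by three are not covered, and we comment on this in Section \ref{outlook}. Appendix \ref{app} computes the index and nullity of the Schwarzschild metric.

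\section{Review of the Einstein operator and of the building blocks}\label{review}

\subsection{The Einstein operator}

For a metric $g$ on an $n$-manifold and symmetric two-tensors $h,h'$ we put
\begin{gather*}
E(g)=\Ric_g+2g,\qquad L=\nabla^*\nabla-2\mathring R,\qquad Q(h)=\langle Lh,h\rangle_{L^2},\\
\beta h=\delta h+\tfrac12 d\,\tr\,h,\qquad (h,h')=\int\langle h,h'\rangle-\tfrac12\tr\,h\;\tr\,h',
\end{gather*}
where $\mathring Rg=\Ric$. Orthogonal complements refer to the usual $L^2$-product. We have
\begin{equation}\label{identities}
dE(h)+\delta^*\beta h=\tfrac12(Lh+E\circ h+h\circ E),\quad \beta\delta^*=\tfrac12(\nabla^*\nabla-\Ric),\quad(\delta^*Y,h)=\langle Y,\beta h\rangle_{L^2},
\end{equation}
and $\beta E(g)=0$. The action $\mathcal A(g)=-\int(\mathrm{scal}+2(n-2))$ satisfies $d\mathcal A(h)=(E(g),h)$.\\

We call a metric $g_0$ \emph{split} if it is locally isometric to a product of copies of $\HH^3$. Then $E(g_0)=0$ and $\mathring R\leq1$. Koiso's Weitzenb\"ock formula \cite[Chapter 12]{Be} gives $\|\nabla h\|^2\geq\langle\mathring Rh,h\rangle+2\|h\|^2$ for compactly supported $h$, and therefore
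\begin{equation}\label{koiso}
Q(h)\geq\tfrac14\big(\|\nabla h\|^2+\|h\|^2\big).
\end{equation}

\subsection{Regular families}

We consider complete metrics $g$ of bounded geometry which, outside a compact set, differ from a split metric $g_0$ by a tensor in $H^\infty=\bigcap_sH^s$. On a non-compact manifold we define $\mathcal A$, up to a constant, by subtracting from the integrand its value at $g_0$ and its linearisation applied to $\chi\cdot(g-g_0)$, where $\chi=1$ near infinity. The linear term is a divergence, so the formula for $d\mathcal A$ is unchanged.

\begin{definition}
Let $U$ be a compact manifold with corners. A \emph{regular family} over $U$ is a smooth bundle of manifolds $M_p$, $p\in U$, trivialised outside a compact set, with metrics $g_p$ as above, one-forms $Y_p\in H^\infty$, and spaces $K_p$ of compactly supported smooth symmetric tensors, such that
\begin{equation}\label{modK}
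E(g_p)+\delta^*Y_p\in K_p
\end{equation}
and the following hold:
\begin{itemize}
\item[(R1)] The derivative at $0$ of $h\mapsto E(g_p+h)+\delta^*_{g_p+h}(Y_p+\beta_{g_p}h)$ induces isomorphisms $H^{s+2}\cap K_p^\perp\to H^s/K_p$.
\item[(R2)] The operator $\beta\delta^*$ is invertible, and with $\pi=1-\delta^*(\beta\delta^*)^{-1}\beta$ the pairing $(\kappa,\pi\,\partial_vg_p)$ of $\kappa\in K_p$ with $v\in T_pU$ is non-degenerate.
\item[(R3)] The minimum of $\mathcal A(g_p)$ is not attained on $\partial U$.
\end{itemize}
\end{definition}

Since $\pi$ annihilates Lie derivatives, (R2) does not depend on a local trivialisation. An Einstein metric with invertible $L$ is a regular family over a point.

\begin{lemma}\label{einstein}
At a minimum of $\mathcal A(g_p)$ we have $E(g_p)=0$ and $Y_p=0$.
\end{lemma}
\begin{proof}
Let $\kappa$ be the left side of (\ref{modK}). By (\ref{identities}), $(E,h)=(E,\pi h)=(\kappa,\pi h)$ for all $h$. At an interior minimum (R2) gives $\kappa=0$. Hence $E=0$, and then $Y_p=0$.
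\end{proof}

\begin{lemma}\label{gluing}
Let $X_i$ be complete split manifolds, possibly with corners, of uniformly bounded geometry. Let $x_i^1,\dots,x_i^J\in X_i$ be points whose mutual distances tend to infinity, with $\partial X_i$ contained in a bounded neighbourhood of them, and suppose that $(X_i,x_i^j)$ converges to $X^j$. Assume that each $X^j$, modified within a compact set containing its boundary, carries a regular family over $U^j$. Then for large $i$ the manifold $X_i$, with all these modifications, carries a regular family over $\prod_jU^j$.
\end{lemma}
\begin{proof}
Cut off $g_p^j-g_0$ and $Y_p^j$ at a radius that tends to infinity sufficiently slowly, and transplant them to $X_i$. With $K=\bigoplus K^j$, the result satisfies (\ref{modK}) up to an error that tends to zero in every $H^s$, together with its derivatives in $p$.

The operators in (R1) are compact perturbations of coercive operators, so they have index zero. If their inverses were not uniformly bounded, there would be $h_i\perp K$ with $\|h_i\|_{H^1}=1$ whose images tend to zero in $H^{-1}/K$. The weak limits at the base points vanish by (R1), so $h_i\to0$ in $L^2$ on every fixed ball about a base point. Outside large balls the operator is close to $\frac12L_{g_0}$. Pairing with $h_i$ now contradicts (\ref{koiso}). The same argument applies to $\beta\delta^*$.

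The implicit function theorem gives exact solutions of (\ref{modK}), with corrections that tend to zero in $C^1(U;H^s)$. Thus (R1) persists, the pairing in (R2) converges to the direct sum of the given pairings, and the action converges uniformly to the sum of the given actions, up to constants.
\end{proof}

\subsection{The Atiyah--Hitchin metric}\label{ahsec}

Let $\AH$ be the moduli space of centred monopoles of charge two \cite{AH}. It is a complete hyperk\"ahler four-manifold with an isometric $\mathrm{SO}(3)$-action, and it retracts onto $\R P^2$. Its end is the quotient of the circle bundle of degree four over the complement of a ball in $\R^3$, by an involution that covers $-1$ and reverses the fibres. The fibre generates $\pi_1(\AH)=\Z_2$. If $R$ is the radius in $\R^3$ and $\omega$ is the invariant connection form of period $\varepsilon$, then a multiple of the metric is
\begin{equation}\label{ahmetric}
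g_{\AH}=V g_{\R^3}+V^{-1}\omega^2+O(e^{-cR/\varepsilon}),\qquad V=1-\frac{\varepsilon}{\pi R}.
\end{equation}
Here and in the next subsection, $\mathcal D$ is the completion of the compactly supported tensors in the norm $\|\nabla h\|$.

\begin{lemma}\label{ahlemma}
On $\AH$ we have $Q(h)\geq c\|\nabla h\|^2$ with $c>0$. On $\AH\times\R^d$, a bounded solution of $Lh=0$ with $|h|\leq CR^{-1/4}$ vanishes.
\end{lemma}
\begin{proof}
A trace-free tensor on $\AH$ is a triple of anti-self-dual forms, on which $L$ is the Hodge Laplacian. So $Q\geq0$, and $Q(h)=0$ forces the three forms to be closed. Let $Lh=0$ on $\AH$, with $h$ decaying like a negative power of $R$, as is the case if $h\in\mathcal D$. The trace vanishes by the maximum principle. The curvature is $O(R^{-3})$, so $\nabla^*\nabla|h|\leq CR^{-3}|h|$, and comparison gives $|h|=O(R^{-b})$ for every $b<1$. Hence $Q(h)=0$. For a closed anti-self-dual form $\alpha$, the refined Kato inequality $|\nabla\alpha|^2\geq\frac32|d|\alpha||^2$ \cite{Se} shows that $|\alpha|^{1/2}$ satisfies the same differential inequality. Thus $|\alpha|=O(R^{-2b})$ and $\alpha\in L^2$. The only $L^2$ harmonic form on the double cover of $\AH$ is, up to scale, odd under the deck transformation \cite{Hi}. So $h=0$. Since $Q$ is a compact perturbation of $\|\nabla h\|^2$ on $\mathcal D$, the first claim follows.

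For the second, let $\psi$ be a test tensor on $\AH$ and $\hat\chi\in C_c^\infty(\R^d\setminus\{0\})$. For $\xi\neq0$ the tensor $(L+|\xi|^2)^{-1}\psi$ decays exponentially. Hence $u=\int\hat\chi(\xi)e^{i\xi y}(L+|\xi|^2)^{-1}\psi\,d\xi$ is integrable with its derivatives, and $\langle h,Lu\rangle=0$. So the Fourier transform of $h$ in $y\in\R^d$ is supported at the origin. Being bounded, $h$ is independent of $y$. Its component along $\AH$ vanishes by the above, and the other components by the maximum principle.
\end{proof}

\subsection{The Schwarzschild metric}

The Riemannian Schwarzschild metric is the complete Ricci-flat metric on $\R^2\times S^{n-2}$ given by
\begin{equation}\label{sch}
g_{\Sch}=f\,d\tau^2+f^{-1}dr^2+r^2g_{S^{n-2}},\qquad f=1-r^{3-n},\qquad \tau\in\R/\tfrac{4\pi}{n-3}\Z .
\end{equation}
It is asymptotic to $S^1\times\R^{n-1}$. Let $\chi_0$ be a radial cut-off that vanishes near $r=1$ and equals $1$ for large $r$. For $v\in\R^{n-1}$ there is a vector field $\xi_v$ of finite energy such that $\chi_0v+\xi_v$ is harmonic. Put $z_v=\mathcal L_{\chi_0v+\xi_v}\,g_{\Sch}$. Then $z_v\in L^2$, $Lz_v=0$, $\beta z_v=0$ and $\tr\,z_v=0$. For $v\ne0$ we have $z_v\neq0$, because Killing fields preserve $r$.

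\begin{lemma}\label{schlemma}
Let $n=6$ or $n\geq9$. On $\mathcal D$ the form $Q$ of $g_{\Sch}$ has index one, and its kernel is $\{z_v\}$.
\end{lemma}

The negative mode is well known, see \cite{GPY,GL}. We prove the lemma in Appendix \ref{app}.

\subsection{Hyperbolic three-manifolds with degenerate ends}

A compact three-manifold is \emph{excellent} if it is Haken, boundary-irreducible, atoroidal and acylindrical. We use the following results.

\begin{itemize}
\item[(H1)] In a compact connected three-manifold without boundary spheres or projective planes, every knot or proper arc is homotopic to one with excellent exterior \cite{My}.
\item[(H2)] Consider a handlebody with a filling lamination in the Masur domain, or an excellent manifold with a filling lamination on each non-toral boundary component. Its interior has a hyperbolic metric with these ending laminations \cite{NS12}. A hyperbolic manifold with finitely generated fundamental group is determined by its topology and end invariants \cite{BCM,Bow}. If the ending laminations are invariant under pseudo-Anosov maps, the injectivity radius is bounded below outside the cusps \cite{Mi}.
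\item[(H3)] Take finitely many compact oriented irreducible atoroidal three-manifolds whose boundary components have genus at least two, none an interval bundle over a closed surface. Glue the boundary components in pairs by maps $f\circ\phi^i$, with $\phi$ pseudo-Anosov. Suppose that on each compressible component the markings from the other side converge, as $i\to\infty$, to a lamination in the Masur domain. These gluings have bounded combinatorics and heights tending to infinity. By \cite{BMNS}, for large $i$ they are hyperbolic and uniformly bilipschitz to the pieces joined by long periodic necks. In particular their injectivity radii are bounded below. The geometric limit based in a piece is the interior of that piece, without cusps, with the limits of the markings as ending laminations.
\item[(H4)] Sufficiently long Dehn fillings of a rank two cusp of a tame hyperbolic manifold are hyperbolic with the same end invariants. The core is a geodesic, and the thick part changes by a bilipschitz map whose constant tends to one \cite{FPS}.
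\end{itemize}

\begin{lemma}\label{handlebody}
Let $\mathcal H_*$ be a handlebody whose fundamental group is free on $\theta_1,\dots,\theta_q,x$, with $q\geq1$. Its interior has hyperbolic metrics whose ending lamination is the attracting lamination of a pseudo-Anosov map acting trivially on $H_1(\partial\mathcal H_*)$, and for which the complex lengths of the $\theta_j$ are arbitrarily close to given values with positive real part.
\end{lemma}
\begin{proof}
By Klein combination, there is a group on the boundary of Schottky space in which the $\theta_j$ have the given lengths and $x$ is parabolic. By \cite[Section 15]{CCHS} it is an algebraic limit of groups $\varrho$ without parabolics and with a degenerate end. The ending lamination $\mathfrak l$ of such a $\varrho$ lies in the Masur domain, which is open. The mapping class group acts minimally on the projective measured laminations. So $\mathfrak l$ is a limit of attracting laminations $\mathfrak l_i$ of conjugates of one pseudo-Anosov element of the Torelli group. Let $\varrho_i$ have ending lamination $\mathfrak l_i$.

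If simple closed curves converge to $\mathfrak l$, then groups in which they are parabolic subconverge \cite{KS}. The lamination $\mathfrak l$ is not realised in the limit, so it is the ending lamination \cite{NS12}, and the limit is $\varrho$ up to complex conjugation; compare \cite[Section 3]{PS}. Applying this to each $\mathfrak l_i$ and then to a diagonal sequence, we obtain $\varrho_i\to\varrho$, after complex conjugation if necessary.
\end{proof}

\section{A decomposition of the sphere}\label{topology}

\subsection{The manifolds $N_m$ and $D_m$}\label{ND}

\begin{lemma}\label{G}
The non-orientable $S^2$-bundle over $S^1$ contains a knot $J$ that generates the fundamental group, meets a fibre in three points, and has hyperbolic exterior $G$. Write the peripheral group as $\langle a,b\mid aba^{-1}=b^{-1}\rangle$, with $b$ the meridian and $a$ any longitude. Then $a$ normally generates $\pi_1G$.
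\end{lemma}
\begin{proof}
Cut the Whitehead link complement along a twice-punctured disc, which is totally geodesic \cite{Ad}. The resulting block is the exterior of three arcs in $S^2\times[0,1]$. One runs from bottom to top, and the other two form a clasp, one with its ends on the bottom and one with its ends on the top. The group of the block is free on meridians $x,y$ of the clasp. The groups of the two thrice-punctured spheres are conjugate to $\langle x,yxy^{-1}\rangle$ and $\langle y,xyx^{-1}\rangle$. Every permutation of the three punctures is realised by isometries of both orientations. Reglue so that the first arc is followed by an arc of the clasp and the result is non-orientable. The three arcs then form the knot $J$.

In $\Pi=\pi_1G/\langle\!\langle a\rangle\!\rangle$ meridians have order at most two. So the images of the groups of the two blocks adjacent to the punctured sphere are quotients of the infinite dihedral group, and both normalise the image $\Pi_0$ of the group of the punctured sphere. Together with $a$ these two groups generate $\pi_1G$, so $\Pi_0$ is normal. Killing $a$ and $b$ kills $\pi_1G$. Hence $\Pi=\Pi_0$ is solvable. In its abelianisation $2b=0$, and the punctured sphere gives $3b=0$. So $\Pi$ is also perfect, and thus trivial.
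\end{proof}

Let $m$ be large and odd. Let $G_m$ and $\hat G_m$ be the cyclic covers of $G$ of degrees $m$ and $2m$. The deck group of $\hat G_m$ is generated by the orientation-reversing involution $\sigma=a^m$ and by $\nu=a^2$, which has order $m$. Define
\[
N^0_m=\hat G_m\text{ filled along }a^{2m},\qquad N_m=\hat G_m\text{ filled along }a^{2m}b^{-2}.
\]
On the Dehn surgery space of $\hat G_1$ \cite{Th}, the complex lengths $u$ of $a^2$ and $v$ of $b$ satisfy $v=i\varkappa u+O(u^3)$, where $\varkappa\neq0$ is real because the cusp is rectangular. The two fillings correspond to $mu=2\pi i$ and $mu-2v=2\pi i$. So both are hyperbolic, with injectivity radius at least $c/m$, and the core $b$ has length $\asymp1/m$ and a tube of radius tending to infinity. Moreover:
\begin{itemize}
\item In $N_m$, the isometry $\nu$ translates the core by $s\asymp m^{-2}$ and rotates about it by an angle $\asymp m^{-1}$.
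\item In $N_m^0$, the core has real length $\varepsilon\asymp1/m$. In Fermi coordinates $(x,\vartheta)\in\R^2\times\R/\varepsilon\Z$ we have $\sigma(x,\vartheta)=(-x,-\vartheta)$, while $\nu$ rotates $x$ by $2\pi/m$.
\end{itemize}

On $N_m^0\times\R$, with last coordinate $t$, let $\varphi$ be the polar angle of $x$ and $R^2=|x|^2+t^2$. Fix a small $t_0>0$ and a function $\alpha(|x|,t)$ that is smooth for $R>0$ and odd in $t$. We require that $\alpha=t/(\pi R)$ for $R\leq t_0$, that $\alpha(0,t)=1/\pi$ for $t>0$, that $\alpha=0$ for $|x|\geq1$, and that $\alpha$ is independent of $t\geq2t_0$. Put
\begin{equation}\label{omega}
\omega=d\vartheta+\varepsilon\alpha\,d\varphi .
\end{equation}
Remove $\{x=0\}$, and fill it in again for $\pm t>0$ using $\vartheta\pm\varepsilon\varphi/\pi$ as fibre coordinate. The slices $t>0$ become copies of $N_m$. For $0<R\leq t_0$ we obtain the circle bundle of degree four with its invariant connection $\omega$. Divide by the involution that acts by $\sigma$ and $t\mapsto-t$, and glue in $\AH$ at $R=0$ as in Section \ref{ahsec}. We denote the part $|t|\leq3t_0$ of the result by $D_m$. Then $\partial D_m=N_m$, and $\nu$ extends to $D_m$, acting on $\AH$ through $\mathrm{SO}(3)$.

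\begin{lemma}\label{D}
The manifold $D_m$ is acyclic, and $\pi_1N_m\to\pi_1D_m$ is onto. The group $\pi_1D_m$ has no non-trivial quotient on which conjugation by $a^2$ induces the identity.
\end{lemma}
\begin{proof}
Up to homotopy, $D_m$ is the union of $G_m$ and $\AH$ along the Klein bottle $\partial G_m$. Since $b$ generates $\pi_1(\AH)$, one of $a^m$ and $(ab)^m=a^mb$ dies in $\AH$. Replacing $a$ by $ab$ does not change $a^2$, so we may assume that $\pi_1D_m=\pi_1G_m/\langle\!\langle a^m\rangle\!\rangle$. This gives the surjectivity. It also gives $\pi_1G/\langle\!\langle a^m\rangle\!\rangle=\pi_1D_m\rtimes\langle a^2\rangle$. The largest quotient in the last claim is therefore $\pi_1G/\langle\!\langle a^m,a^2\rangle\!\rangle$, which is trivial by Lemma \ref{G}.

As in that lemma, $2b=3b=0$ shows that $H_1(D_m)=0$. By excision, $H_*(D_m,\AH)$ is the homology of the non-orientable $S^2$-bundle relative to a generating circle. This is $\Z_2$, in degree two. It maps onto $\widetilde H_*(\AH)=H_1(\AH)=\Z_2$, hence isomorphically.
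\end{proof}

\subsection{Coloured three-manifolds}\label{coloured}

Fix $k\geq2$. A \emph{colouring} of a closed oriented surface is a decomposition into connected subsurfaces $A_1,\dots,A_k$ of negative Euler characteristic, any two of which meet in exactly two circles. Then $\chi(A_c)=-2q_c$ with $q_c\in\mathbb N$, and the genus is $q+1$, where $q=\sum q_c$. We write $A_I=\bigcup_{c\in I}A_c$, and call $I\subset\{1,\dots,k\}$ \emph{proper} if neither $I$ nor its complement $\bar I$ is empty.

Let $P$ be a compact connected oriented three-manifold with coloured boundary, and let $\theta_0,\dots,\theta_q$ be a link in $P$. We give the components with $j\geq1$ colours $c(j)$, using the colour $c$ exactly $q_c$ times. Let $P^\circ$ be the exterior of the link, $T_j$ the torus around $\theta_j$, and $\mu_0$ the meridian of $\theta_0$.

\begin{definition}
These data are \emph{admissible} if:
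\begin{itemize}
\item[(A1)] The $\theta_j$ normally generate $\pi_1P$.
\item[(A2)] The maps $\bigoplus_jH_i(T_j)\to H_i(P^\circ)$, $i=1,2$, and $H_1(\partial P)\to H_1(P^\circ)$ are isomorphisms.
\item[(A3)] For every proper $I$ we have $H_1(P^\circ)=H_1(A_I)\oplus\Z\mu_0\oplus\bigoplus_{j\geq1,\;c(j)\notin I}H_1(T_j)$.
\end{itemize}
\end{definition}

Choose $m_1,\dots,m_k$, and write $N_c,D_c,\nu_c$ for the corresponding objects and $\mathbf N=\prod N_c$. By (A2), $H_1(P)$ is free on the $\theta_j$. We use $\tw$ for the flat bundles with monodromy $\theta_0\mapsto1$ and $\theta_j\mapsto\nu_{c(j)}$. Define
\begin{equation}\label{MP}
M(P)=\Big\{(p,y_1,\dots,y_k)\in P\tw\textstyle\prod D_c\;\Big|\;y_c\in N_c\text{ unless }p\in A_c\Big\}.
\end{equation}
This closed $(3k+3)$-manifold arises from $P$ in $k$ steps, each of which replaces a manifold $Z_+$ with a distinguished face $A$ by $(Z_+\tw N_c)\cup(A\tw D_c)$.

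For $j\geq1$, let $\hat\theta_j\subset P\tw N_{c(j)}$ be the lift of $\theta_j$ whose monodromy moves along the core of $N_{c(j)}$ by $a^2$, and let $F_j=\prod_{c\neq c(j)}N_c$. Replace a neighbourhood $\hat\theta_j\times D^5\times F_j$ by $D^2\times S^4\times F_j$. Also perform surgery on the circle $\theta_0\times\{\mathrm{pt}\}$. We call the result $M^\sharp(P)$. The framings of the circles will not matter.

\begin{theorem}\label{sphere}
For admissible data, $M^\sharp(P)$ is diffeomorphic to the standard sphere $S^{3k+3}$.
\end{theorem}
\begin{proof}
By Lemma \ref{D}, $\pi_1M^\sharp(P)$ is a quotient of $\pi_1(P\tw\mathbf N)$. The image of $\pi_1N_c$ is a quotient of $\pi_1D_c$. If $c(j)=c$, then $\hat\theta_j$ acts on it as conjugation by $a^2$, and $\hat\theta_j$ has been killed. So this image is trivial, and $M^\sharp(P)$ is simply connected by (A1).

It now suffices to show that $M^\sharp(P)$ bounds an acyclic manifold. Such a manifold is parallelisable and has vanishing signature and Kervaire invariant, so its boundary is then the standard sphere \cite{KM}. Dropping the condition on $y_k$ in (\ref{MP}) gives a manifold bounded by $M(P)$. The surgeries with $c(j)<k$ extend over it, with $D_k$ in place of the factor $N_k$ of $F_j$. For $c(j)=k$ attach $D^2\times D^5\times F_j$, and for $j=0$ attach a two-handle. We obtain $\mathcal W$ with $\partial\mathcal W=M^\sharp(P)$.

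Let $\mathcal W^\circ$ be the part of $\mathcal W$ over $P^\circ$, let $\mathcal T_j$ be the part over $T_j$, and let $\mathcal V_j$ be the part cut off by $\mathcal T_j$. Each $N_c$ is a homology sphere and $H^4(P)=0$, so there is a class $u_c\in H^3(P\tw N_c)$ restricting to a generator on the fibre. Passing to homology relative to the part over $A_I$, capping with $\prod_{c\in I}u_c$ and projecting, we get a map
\begin{equation}\label{hochster}
H_*(\mathcal W^\circ)\longrightarrow\bigoplus_{I\subset\{1,\dots,k-1\}}H_{*-3|I|}(P^\circ,A_I).
\end{equation}
It is defined over every open subset of $P^\circ$, and it is an isomorphism over small balls because the $D_c$ are acyclic. By Mayer--Vietoris it is an isomorphism. In the same way $H_*(\mathcal T_j)=\bigoplus_IH_{*-3|I|}(T_j)$.

We claim that $H_*(\mathcal T_j)\to H_*(\mathcal V_j)$ is onto, and that its kernel is the sum over $I$ of $H_2(T_j)$ and the following subgroup of $H_1(T_j)$:
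\[
\begin{cases}H_1(T_j)&c(j)\notin I\\0&c(j)\in I\end{cases}\quad(j\geq1),\qquad\qquad
\begin{cases}H_1(T_0)&I=\emptyset\\ \Z\mu_0&I\neq\emptyset\end{cases}\quad(j=0).
\]
For $j=0$ and for $c(j)=k$ this is immediate. For $c=c(j)<k$, the piece $\mathcal V_j$ is the product of the other factors with the six-manifold $V$ obtained from $(S^1\times D^2)\tw N_c$ by surgery on $\hat\theta_j$. We have $H_1(V)=H_2(V)=0$, and $H_3(V)=\Z$ is generated by the fibre. Duality gives $H_4(\partial V)\cong H_4(V)$ and $H_5(V)=0$. So $H_*(\partial V)\to H_*(V)$ is onto, with kernel the homology in degrees $1$, $2$ and $5$. This is the claim.

By Mayer--Vietoris, $\mathcal W$ is acyclic if the sum of these kernels maps isomorphically onto $\widetilde H_*(\mathcal W^\circ)$. For the summand $I=\emptyset$ of (\ref{hochster}) this is (A2). For $I\neq\emptyset$, the surface $A_I$ is connected with non-empty boundary, and $H_1(A_I)$ injects into $H_1(P^\circ)$. So $H_*(P^\circ,A_I)$ consists of $H_2(P^\circ)$ and $H_1(P^\circ)/H_1(A_I)$, and we conclude by (A2) and (A3).
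\end{proof}

\subsection{Solving the homological conditions}

There are exponentially many conditions in (A3). Nevertheless they can be met at the same time, once the faces have large genus.

\begin{proposition}\label{lattice}
There are a coloured surface $\Sigma$, a decomposition $H_1(\Sigma)=\Lambda_0\oplus\Lambda_1\oplus\dots\oplus\Lambda_k$ that is orthogonal for the intersection form, with ranks $2,2q_1,\dots,2q_k$, and a primitive $\mu\in\Lambda_0$, such that for every proper $I$
\[
H_1(\Sigma)=H_1(A_I)\oplus V_I,\qquad V_I:=\Z\mu\oplus\textstyle\bigoplus_{c\in\bar I}\Lambda_c .
\]
\end{proposition}
\begin{proof}
Start with any coloured surface and any decomposition of $\Lambda=H_1(\Sigma)$ with these ranks. The genus is at least three. The sublattices $W_I=H_1(A_I)$ and $V_I$ are primitive of complementary ranks, and $W_{\bar I}=W_I^\perp$, $V_{\bar I}=V_I^\perp$. Adding a handle to $A_c$ adds a symplectic plane $\Delta$ to $\Lambda_c$. It is added to $W_I$ if $c\in I$, and to $V_I$ otherwise. Call a family $(W_I)$ \emph{solvable} if, after finitely many such additions, one symplectic automorphism takes every $W_I$ to a complement of $V_I$. We must show that our family is solvable.

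Let $e_{\pm1},e_{\pm2},\dots$ be a symplectic basis of $\Lambda$, let $\mathsf e_{ij}$ be the matrix units, and let $\dagger$ denote the symplectic adjoint, so that $\mathsf e_{ij}^\dagger=\pm\mathsf e_{-j,-i}$. For $|i|\neq|j|$ and an integer-valued function $f$ on the proper sets, put
\[
\Gamma_{ij}(f)_I=1+f(I)\,\mathsf e_{ij}-f(\bar I)\,\mathsf e_{ij}^\dagger .
\]
These families satisfy $\Gamma_{\bar I}=(\Gamma_I^\dagger)^{-1}$. They are additive in $f$, and $[\Gamma_{ij}(f),\Gamma_{jl}(f')]=\Gamma_{il}(ff')$ for distinct $|i|,|j|,|l|$. Let $f_c(I)$ be $1$ if $c\notin I$ and $0$ otherwise, and let $\mathcal G$ be the group generated by all $\Gamma_{ij}(f_c)$. It contains $\Gamma_{ij}(1-f_c)=\Gamma_{-j,-i}(\pm f_c)$. Hence it contains $\Gamma_{ij}(f)$ for the indicator function $f$ of any single proper set. The matrices $1+\mathsf e_{ij}$ with $|i|\neq|j|$ generate $\mathrm{SL}(\Lambda)$. So the values of an element of $\mathcal G$ can be prescribed freely in $\mathrm{SL}(\Lambda)$ on one set from each pair $\{I,\bar I\}$. Choose them so that $\Gamma_IW_I\oplus V_I=\Lambda$. Taking orthogonal complements gives the same for $\bar I$.

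It remains to show that $(W_I)$ is solvable if $(\Gamma_{ij}(f_c)_IW_I)$ is. Add a plane $\Delta=\langle e_o,e_{-o}\rangle$ of colour $c$, and consider the symplectic automorphism $\Phi=\Gamma_{io}(1)\Gamma_{oj}(1)$. The $\Lambda$-block of $\Phi$ is $1+\mathsf e_{ij}$, and that of $\Phi^{-1}$ is $1+\mathsf e_{ij}^\dagger$. So for $W,V\subset\Lambda$,
\begin{align*}
\Phi W\text{ complements }V\oplus\Delta&\iff(1+\mathsf e_{ij})W\text{ complements }V,\\
\Phi(W\oplus\Delta)\text{ complements }V&\iff(1-\mathsf e_{ij}^\dagger)W\text{ complements }V.
\end{align*}
These are the cases $c\notin I$ and $c\in I$. They remain valid if $\Lambda$ is first enlarged by other planes. Thus, if $\Psi$ solves $(\Gamma_{ij}(f_c)_IW_I)$, then $(\Psi\oplus1_\Delta)\Phi$ solves $(W_I)$.
\end{proof}

\section{Einstein metrics on the local models}\label{blocks}

In this section $\rho\leq1$ is a weight function with bounded gradient, and the curvature is $O(\rho^{-2})$. H\"older norms are taken on local covers of balls of radius comparable to $\rho$, rescaled to unit size. Closeness of metrics is meant in the same scale-invariant sense. We write
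\[
\|h\|_e^2=\int|\nabla h|^2+\rho^{-2}|h|^2,\qquad\|h\|_{e,2}^2=\|h\|_e^2+\int\rho^2|\nabla^2h|^2 .
\]
If two metrics are $o(1)$-close in $C^2$, their forms $Q$ differ by $o(1)\|h\|_e^2$.

\subsection{Closing up the faces}

Let $Z$ be a complete manifold of bounded geometry with $E(g_Z)=0$. Let $\iota$ be an isometric involution whose fixed set is a compact hypersurface $Z^\iota$ bounding a fundamental domain $Z_+$. Suppose we are given an $\iota$-invariant map from $Z$ to a manifold $C$ with finitely generated fundamental group. We call $Z$ \emph{stable} if $Q(h)\geq c\|h\|^2$, with one constant $c>0$, on the pull-backs of all finite covers of $C$.

\begin{proposition}\label{faces}
Let $Z$ be stable and let $m$ be odd and sufficiently large. For every monodromy $\pi_1C\to\langle\nu\rangle$, the manifold
\[
Z'=(Z_+\tw N_m)\cup(Z^\iota\tw D_m)
\]
has a stable metric with $E=0$ that differs from $g_Z+g_{N_m}$, outside a compact set, by a tensor in $H^\infty$. It is invariant under the isometries of $Z$ that commute with $\iota$ and preserve $Z_+$ and the map to $C$.
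\end{proposition}
\begin{proof}
\textit{The approximate metric.} In the construction of Section \ref{ND}, let $t$ be the signed distance to $Z^\iota$, and take $3t_0$ smaller than the width of a collar. All the choices below are $\nu$-invariant, so they make sense on the flat bundle. Let $\rho\asymp\min(1,\varepsilon+R)$. Unit balls have volume at least $c\varepsilon$.

Replacing $d\vartheta$ by (\ref{omega}) in the metric of $N_m^0$ gives metrics $g_N(t)$ on the slices. For $t\geq2t_0$ this is a metric on $N_m$ whose error $E$ is $O(\varepsilon)$ and is supported in a set of volume $O(\varepsilon)$. Koiso's inequality and local elliptic estimates bound $L^{-1}$ in the norm $\|h\|_{C^{2,\alpha}}+\varepsilon^{-1/2}\|h\|_{H^2}$, and likewise with more derivatives. So a $\nu$-invariant correction of norm $O(\varepsilon)$ makes the metric hyperbolic, and by Mostow rigidity we obtain $g_{N_m}$. We switch this correction on over $2t_0\leq t\leq3t_0$, and symmetrically for $t<0$.

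Put $g^\flat=g_Z+g_N(t)$ and $g^e=|dx|^2+dt^2+\omega^2$. Since $Z^\iota$ is totally geodesic, $g^\flat=g^e+g_{Z^\iota}+O(R^2)$. Add $g_{\AH}-g^e$ to $g^\flat$, cut off at $R\asymp t_0$, and cut off the term $O(R^2)$ at $R\asymp\varepsilon$. This defines a metric $g$ on $Z'$. Locally, it is $O(\varepsilon/\rho)$-close to $g_Z+g_{\HH^3}$ for $R\gg\varepsilon$, and $O(\rho^2)$-close to $g_{\AH}+g_{Z^\iota}$ for $R\leq t_0$. Therefore $|E(g)|\leq C\min(1,\varepsilon\rho^{-3})$. In the norms
\[
\|h\|=\|\rho^{1/4}h\|_{C^{2,\alpha}}+\varepsilon^{-1/2}\|h\|_{e,2},\qquad\|f\|'=\|\rho^{9/4}f\|_{C^\alpha}+\varepsilon^{-1/2}\|\rho f\|_{L^2}
\]
this gives $\|E(g)\|'\leq C\varepsilon^{3/4}$, the region $t\geq2t_0$ contributing $O(\varepsilon)$.\\

\textit{Coercivity.} We claim that, uniformly in $m$ and in the cover,
\begin{equation}\label{coercive}
Q(h)\geq c\|h\|_e^2.
\end{equation}
Take cut-offs with $\chi_1^2+\chi_2^2=1$ and $|d\chi_i|\leq C/(\rho|\log\varepsilon|)$ that vary only where $\varepsilon^{2/3}\leq\rho\leq\varepsilon^{1/3}$. Then $Q(h)=Q(\chi_1h)+Q(\chi_2h)+o(1)\|h\|_e^2$, so we may treat the two regions separately.

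Where $\rho\leq\varepsilon^{1/3}$ we compare with $\AH\times Z^\iota$. The claim follows from Lemma \ref{ahlemma} and Hardy's inequality on $\AH$, since the curvature of $Z^\iota$ is $o(\rho^{-2})$.

Where $\rho\geq\varepsilon^{2/3}$ we pass to the double cover and compare with $g^\flat$. The splitting $TZ\oplus TN$ is parallel up to $o(\rho^{-1})$, and the curvature is that of $Z\times\HH^3$ up to $o(\rho^{-2})$. So, up to $o(1)\|h\|_e^2$, the form $Q$ is the sum of its values on the three blocks of $h$. For the $NN$-block we use Koiso's inequality along the fibres. For the mixed block we use Bochner's inequality $\|\nabla\xi\|^2\geq-\int\Ric(\xi,\xi)$ for one-forms along the fibres. Off the null set $x=0$, the leaves tangent to $TZ$ are finite covers of $Z$ pulled back from $C$, and for the $ZZ$-block we use stability along these leaves. Together this bounds $\|\nabla h\|^2+\|h\|^2$, and Hardy's inequality in codimension three gives (\ref{coercive}).\\

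\textit{The inverse.} By (\ref{coercive}), $L$ is invertible and $\|h\|_{e,2}\leq C\|\rho Lh\|_{L^2}$. Suppose that $\|h_i\|=1$ and $\|Lh_i\|'\to0$ along a sequence $m\to\infty$. Then $\varepsilon^{-1/2}\|h_i\|_{e,2}\to0$. By Schauder estimates there are points $x_i$ at which $\rho^{1/4}|h_i|\geq c$, and by the volume bound $\rho(x_i)\to0$. Rescale at $x_i$ and pass to a limit. If $\rho(x_i)/\varepsilon$ is bounded, the limit contradicts Lemma \ref{ahlemma}. Otherwise the circle collapses, and the components of the limit are harmonic functions on $(\R^3\setminus\{0\})\times\R^d$, not all zero, bounded by $CR^{-1/4}$. They extend harmonically across $R=0$ and vanish by the mean value property, a contradiction. So $\|h\|\leq C\|Lh\|'$.\\

\textit{The solution.} We solve $E(g+h)+\delta^*_{g+h}\beta_gh=0$. By (\ref{identities}) the linear part is a small perturbation of $\frac12L$. On a ball of radius $\varsigma$ the non-linear part has Lipschitz constant $C\varepsilon^{-1/4}\varsigma$. The contraction principle gives a unique small solution, with $\|h\|\leq C\varepsilon^{3/4}$. In particular $g+h$ is $O(\varepsilon^{1/2})$-close to $g$, so (\ref{coercive}) persists. Its Ricci curvature is $-2+o(\rho^{-2})$, so $\beta\delta^*$ is positive by Hardy's inequality. Applying $\beta_{g+h}$ to the equation gives $\beta_gh=0$, and thus $E(g+h)=0$. Invariance follows from uniqueness.
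\end{proof}

\subsection{Surgery along a short geodesic}

We consider split $n$-manifolds $X$ of two types, depending on a parameter $\eta\to0$. We put $\ell=\eta^2$.

\begin{itemize}
\item \textit{Type I.} Here $n=6$, $\eta=1/m$ and $X=(\HH^3\times N_m)/\langle(\gamma,\nu)\rangle$. The loxodromic $\gamma$ has translation length in $[s,2s]$ and rotation angle of size in $[\eta,2\eta]$. We let $\Theta$ be the flat torus formed by the axis of $\gamma$ and the core of $N_m$.
\item \textit{Type II.} Here $X=B\tw\mathbf N$ with $\mathbf N$ fixed and $n\geq9$. The hyperbolic manifold $B$ has a geodesic $\theta_0$ of length $\ell$ and rotation angle $\asymp\eta$, along which the monodromy is trivial. Outside the Margulis tube of $\theta_0$, its injectivity radius is uniformly bounded below. We let $\Theta=\theta_0\times\mathbf N$.
\end{itemize}

In both cases the screw motions through $(\gamma,a^2)$, respectively $\theta_0$, define a free isometric circle action near $\Theta$. Its orbits in $\Theta$ are geodesics of one length $\ell_0\asymp\ell$. In the metric $\eta^{-2}g_0$ the normalised generator has bounded derivatives, and the orbit $p$ with normal coordinate $y$ has $g_0$-length
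\begin{equation}\label{length}
\ell_p=\ell_0\big(\sqrt{1+|Ay|^2}+o(1)\big)\qquad\text{in }C^\infty,
\end{equation}
where $A$ and $A^{-1}$ are bounded. Let $U$ be the space of orbits with $|y|\leq r_0$, for a small fixed $r_0$. It is a disc bundle over $\Theta/S^1$, and we measure derivatives on it with $\eta^{-2}g_0$. Every $p\in U$ has an embedded tube of $g_0$-radius $r_0\eta$.

Let $\rho\asymp\min(1,\ell+\mathrm{dist}(\cdot,p))$. Then
\begin{equation}\label{hardyvol}
\int\rho^{-2}f^2\leq C\|f\|_{H^1}^2,\qquad\mathrm{vol}\,B(x,\rho(x))\geq c\,\ell^{n-2}\rho(x)^2 .
\end{equation}
For the first inequality, combine Hardy's inequality in the tube about $p$ with Hardy's inequality about $\Theta$ in type I, where the codimension is four, and about the nearest geodesic orbit in type II. For the second, balls of radius $\rho$ in the first hyperbolic factor have volume at least $c\ell\rho^2$, and balls in the fibre have volume at least $c\ell^{n-3}$.

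\begin{proposition}\label{surgery}
For small $\eta$, the manifolds obtained from $X$ by surgery along the orbits $p\in U$ carry a regular family over $U$. Moreover, as $\eta\to0$:
\begin{itemize}
\item[(a)] $\mathcal A(g_p)=\mathrm{const}+c_n\ell_p^{n-2}+o(\ell^{n-2})$ in $C^2(U)$, with $c_n>0$.
\item[(b)] $Q$ has index at most one on $K_p^\perp$.
\item[(c)] If $\lambda$ is the bottom of the spectrum of $L$, then $\ell_p^2\lambda$ tends to a negative constant.
\end{itemize}
\end{proposition}
\begin{proof}
\textit{The approximate metric.} In circle-invariant Fermi coordinates about $p$, the metric $g_0$ is the flat metric of $(\R/\ell_p\Z)\times\R^{n-1}$ plus a term $O(\rho/\eta)$. Scale (\ref{sch}) so that its circle has length $\ell_p$. Add its difference from the flat metric, which is $O((\ell/\rho)^{n-3})$, cut off at $\rho\asymp r_0\eta$. Cut off the term $O(\rho/\eta)$ at $\rho\asymp\ell$. The resulting metric $\tilde g_p$ equals $g_0$ outside the tube, and the cross terms and cut-offs give
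\[
\rho^2|E(\tilde g_p)|\leq C\eta\,(\ell/\rho)^{n-4}.
\]
We use the norms
\[
\|h\|=\|h\|_{C^{2,\alpha}}+\ell^{1-n/2}\|h\|_{e,2},\qquad\|f\|'=\|\rho^2f\|_{C^\alpha}+\ell^{1-n/2}\|\rho f\|_{L^2}.
\]
Since $n\geq6$, we have $\|E(\tilde g_p)\|'\leq C\eta$.

To compare nearby $p$ we use circle-equivariant diffeomorphisms of $X$, supported in the tube and with bounded derivatives in $\eta^{-2}g_0$, that match the Fermi coordinates near the orbits up to the ratio of the lengths $\ell_p$. After this identification the $p$-derivatives of $\tilde g_p$ are bounded, and those of $E(\tilde g_p)$ obey the same estimate as $E(\tilde g_p)$.\\

\textit{The linear problem.} Let $K_p=\{\chi_1z_v\}$, for a fixed radial bump function $\chi_1\geq0$ on the Schwarzschild manifold. By Lemma \ref{schlemma}, $Q$ is non-degenerate of index one on $\mathcal D\cap K^\perp$. Rescale by $\ell_p^{-2}$, and consider a sequence $h_i$ with $\|h_i\|_e=1$ as $\eta\to0$. A subsequence has a weak limit in $\mathcal D$. If this limit is zero, then
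\begin{equation}\label{liminf}
\liminf Q(h_i)>0.
\end{equation}
Indeed, $h_i\to0$ in $L^2$ on every bounded region, and outside a large such region $\tilde g_p$ is close to $g_0$, so that (\ref{koiso}) and (\ref{hardyvol}) apply.

It follows that $Q$ is uniformly non-degenerate on $K_p^\perp$. It also follows that $Q$ is lower semicontinuous under these weak limits, so that a negative two-plane in $K_p^\perp$ would converge to a non-positive two-plane in $\mathcal D\cap K^\perp$. This gives (b). Local elliptic estimates and the volume bound in (\ref{hardyvol}) now bound the inverse of $L:K_p^\perp\to\{f\}/K_p$ in the norms $\|\cdot\|$ and $\|\cdot\|'$. The same cut-off at a large radius shows that $\ell_p^2\lambda$ tends to the negative eigenvalue of the Schwarzschild metric, which is (c). All of this holds equally for metrics that are $o(1)$-close to $\tilde g_p$.

The contraction principle gives $h_p\perp K_p$ such that $g_p=\tilde g_p+h_p$ and $Y_p=\beta_{\tilde g_p}h_p$ satisfy (\ref{modK}). The norms of $h_p$ and of its $p$-derivatives are $O(\eta)$. The operator in (R1) is a small perturbation of $\frac12L$, and $\beta\delta^*$ is uniformly coercive by (\ref{hardyvol}).\\

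\textit{The action.} Passing from $\tilde g_p$ to $g_p$ changes $\mathcal A$ by $O(\eta^2\ell^{n-2})$. Split the integral for $\mathcal A(\tilde g_p)-\mathcal A(g_0)$ at $\rho=b\ell$, with $b$ large and fixed. The inner part is $o(\ell^{n-2})$, since $g_{\Sch}$ is scalar-flat. In the outer part, the terms of higher order in $\varsigma=\tilde g_p-g_0$ contribute $O(b^{3-n}\ell^{n-2})$. The linear term is a divergence, and gives the flux of $\mathrm{div}\,\varsigma-d\,\tr\,\varsigma$ through $\rho=b\ell$. For the leading term $r^{3-n}(dr^2-d\tau^2)$ of (\ref{sch}), the flux density is $r^{2-n}>0$. Letting $\eta\to0$ and then $b\to\infty$ gives (a) in $C^0$. The same estimates bound the third derivatives of $\ell^{2-n}\mathcal A(g_p)$, so (a) holds in $C^2$. With (\ref{length}), this gives (R3).\\

\textit{The pairing.} Let $v\in T_pU$ be a unit vector, and let $\Xi$ be the corresponding derivative of the comparison diffeomorphisms. Rescale by $\ell_p^{-2}$ and put $w=\eta(\partial_vg_p-\mathcal L_{\chi_0\Xi}\,g_p)$, so that $\pi w=\eta\,\pi\partial_vg_p$. Where $\chi_0=1$ the contribution of $g_0$ cancels. That of $\varsigma$ is $O(r^{2-n}+\eta r^{3-n})$. That of $h_p$ tends to zero locally, and it is bounded in $L^2$ because the rescaled weight is at most $C\eta^{-2}$. So $w$ is bounded in $L^2$, and converges weakly to a non-zero multiple of $\mathcal L_{\chi_0v}\,g_{\Sch}$.

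For $\kappa\in K_p$ we have $(\kappa,\pi w)=(\kappa-\delta^*\zeta,w)$, where $\beta\delta^*\zeta=\beta\kappa$. This equation is uniformly coercive and its right side has fixed compact support. Hence $\delta^*\zeta$ converges strongly in $L^2$ to the corresponding tensor for $g_{\Sch}$. In the limit $\kappa-\delta^*\zeta$ lies in the kernel of $\beta$, so we may replace $\mathcal L_{\chi_0v}\,g_{\Sch}$ by $z_v$. As $\beta z_v=0$ and $\tr\,z_v=0$, the pairing tends to a non-zero multiple of $\langle\kappa,z_v\rangle$. This is non-degenerate, which proves (R2).
\end{proof}

\subsection{Avoiding the resonances}

\begin{proposition}\label{branes}
Let $m$ be sufficiently large, and let $F$ be any closed split manifold. There is a non-empty open set of complex lengths of $\gamma$ for which, with $X$ of type I, the manifold obtained from $X\times F$ by surgery along the product of an orbit with $F$ carries a regular family.
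\end{proposition}
\begin{proof}
Translations along the axis of $\gamma$ act isometrically on $X$ and transitively on the circle $\Theta/S^1$. The family of Proposition \ref{surgery} is equivariant. By (a) and (\ref{length}), the action has exactly one minimum on each fibre of $U\to\Theta/S^1$. So the minima form a circle of mutually isometric Einstein metrics. Let $g$ be one of them. We first show that $\lambda$ is the only negative eigenvalue of $L_g$.

The Hessian $\mathsf H(h,h')=(dE(h),h')$ of $\mathcal A$ annihilates Lie derivatives. Every tensor is the sum of a transverse traceless (TT) tensor, a tensor $fg$ and a Lie derivative. The first two summands are $\mathsf H$-orthogonal, $\mathsf H=\frac12Q$ on TT tensors, and $\mathsf H(fg,fg)<0$ for $f\neq0$ because the scalar curvature is negative \cite[Chapter 4]{Be}. Let $w_v$ and $f_vg$ be these two parts of $\partial_vg_p$. Since we are at a minimum,
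\begin{equation}\label{hess}
\mathsf H(w_v,w_v)\geq-\mathsf H(f_vg,f_vg)\geq0 .
\end{equation}
Differentiating (\ref{modK}) shows that $\mathsf H(w_v,h)=0$ for every TT tensor $h\perp K$. If $w_v\perp K$, then (\ref{hess}) gives $f_v=0$. Then $\pi\partial_vg_p=w_v$, and $v=0$ by (R2). So the TT tensors are the $\mathsf H$-orthogonal sum of $\{w_v\}$ and the TT tensors in $K^\perp$. By (\ref{hess}) and (b), $Q$ has index at most one on TT tensors. Finally, $\delta L=(\nabla^*\nabla+2)\delta$ and $\tr\,L=(\nabla^*\nabla+4)\tr$, so eigentensors with negative eigenvalue are TT. This proves the assertion.

The eigenvalue $\lambda$ is a continuous function of $\gamma$. Indeed, nearby $\gamma$ give manifolds $X$ that are uniformly close in $C^\infty$, and the minimum is unique up to isometry. When the translation length of $\gamma$ goes from $s$ to $2s$, the length $\ell_0$ is multiplied by $\sqrt{5/2}$. So $\lambda$ is not constant, by (c). The spectrum of the Laplacian of $F$ is discrete. Hence it does not contain $-\lambda$, for $\gamma$ in a non-empty open set.

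For such $\gamma$ consider the metrics $g_p+g_F$, with the same $Y_p$ and $K_p$. They satisfy (\ref{modK}) and (R2). At a minimum, the operator in (R1) is $\frac12L_{g+g_F}$. It is coercive on the mixed block by Bochner's inequality, and on the $FF$-block by (\ref{koiso}). On the remaining block we decompose along the eigenfunctions of $F$, with eigenvalues $\varkappa$. The constant mode is covered by (R1) for $g$. On the other modes we obtain $L_g+\varkappa$ with $\varkappa>0$ and $\varkappa\neq-\lambda$, and these operators are uniformly invertible. So (R1) holds on the circle of minima, and therefore on a closed tubular neighbourhood of it. Over this neighbourhood (R3) holds too.
\end{proof}

\section{Negative Einstein metrics on spheres}\label{assembly}

\begin{theorem}\label{main}
Let $n=3k+3$ with $k\geq2$. Then the standard sphere $S^n$ carries metrics with $\Ric=-2g$ and arbitrarily large volume. In particular, it has infinitely many pairwise non-homothetic Einstein metrics of negative scalar curvature.
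\end{theorem}
\begin{proof}
The order of the following choices matters.\\

\textit{Step 1: the faces.} Let $\Sigma$ be as in Proposition \ref{lattice}, and let $\psi$ be a pseudo-Anosov map of $\Sigma$ acting trivially on homology. Regard $C=\Sigma\times[0,1]$ as a manifold with faces $A_c\times\{0\}$. Reflecting in the faces gives a manifold $\widetilde C$ with a $\Z_2^k$-action, made of $2^k$ copies of $C$. It retracts onto a locally $\mathrm{CAT}(-1)$ complex of hyperbolic surfaces glued along geodesics. So it is irreducible and atoroidal, and its $2^k\geq4$ boundary components are incompressible.

Glue an excellent manifold to each boundary component by $\psi^i$, equivariantly, and apply (H3). By \cite{DL} we may take $\Z_2^k$ to act isometrically. Its mirrors are totally geodesic surfaces homotopic into $\widetilde C$, so they remain at bounded distance from this piece, and the action passes to the limit. The boundary of a fundamental domain is homotopic to a boundary component of $\widetilde C$, hence parallel to it. The quotient of the limit is therefore a hyperbolic manifold $C_\infty\cong\Sigma\times[0,\infty)$ with totally geodesic faces $A_c$ meeting at right angles. By (H2), the same limit arises in every such equivariant gluing covered by (H3).

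The developed manifold is stable by (\ref{koiso}). Apply Proposition \ref{faces} to the $k$ reflections in turn. At each stage there are finitely many monodromies. We choose $m_c$ large enough for all of them, and large enough for Proposition \ref{branes}. This fixes $\mathbf N$. For every monodromy, the manifold obtained from $C_\infty\tw\mathbf N$ by closing up the faces as in (\ref{MP}) carries a regular family over a point.\\

\textit{Step 2: the coloured geodesics.} Apply Proposition \ref{branes} to $N_c$ and $F=\prod_{c'\neq c}N_{c'}$, for each $c$. By Lemma \ref{handlebody} there is a hyperbolic handlebody $\mathcal H_*$, with a Torelli pseudo-Anosov map $\phi_*$, in which the complex length of $\theta_j$ lies in the open set of the colour $c(j)$, for $j=1,\dots,q$. Its injectivity radius is bounded below by (H2).

The handlebody $\mathcal H_*$ retracts onto a rose. For each $j$ take the cover of the rose with group $\langle\theta_j\rangle$, and in it a large neighbourhood of the core loop. The disjoint union of these finite graphs extends to a connected finite cover of the rose. We thus obtain finite covers of $\mathcal H_*$ to which each $\theta_j$ lifts, and in which the tube radii and mutual distances of the chosen lifts tend to infinity. Their injectivity radii are uniformly bounded below.

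By Lemma \ref{gluing} we can fix one such cover $\mathcal H$ with the following property. For every monodromy with $\theta_j\mapsto\nu_{c(j)}$, the manifold obtained from $\mathcal H\tw\mathbf N$ by surgery along $\hat\theta_j\times F_j$, $j=1,\dots,q$, carries a regular family. From now on $\theta_j$ denotes the chosen closed geodesic in $\mathcal H$.

A power of $\phi_*$ lifts to a pseudo-Anosov map $\phi$ of $S=\partial\mathcal H$, whose attracting lamination is the ending lamination of $\mathcal H$. Let $z\in H_1(S)$ be the transfer of a class on $\partial\mathcal H_*$ that represents $x$. Then $\phi(z)=z$. In $H_1(\mathcal H)$ the class $z$ is the sum of all edges over $x$, so it is primitive modulo the $\theta_j$.\\

\textit{Step 3: the last geodesic.} Let $P'$ be a handlebody of genus $q+1$. Embed $\mathcal H$ in its interior so that $\theta_1,\dots,\theta_q$ become part of a free basis of $\pi_1P'$, and $z$ generates the quotient $\pi_1P'/\langle\!\langle\theta_1,\dots,\theta_q\rangle\!\rangle=\Z$. Applying (H1) to one handle, we arrange that the exterior $O$ of $\mathcal H$ is excellent. In a collar $S\times[0,1]$ between $\mathcal H$ and $O$, choose a knot $\mathsf K$ in the class $z$ with excellent exterior. Let $B$ be the result of an integral surgery on $\mathsf K\subset S\times[0,1]$. The core $\theta_0$ of the surgery is homotopic to the meridian of $\mathsf K$.

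Give the complement of $\mathsf K$ the hyperbolic metric that has the repelling lamination of $\phi$ as ending lamination at both ends, and let the surgery coefficient tend to infinity. Then $B$ is eventually excellent. By (H4) it has a hyperbolic metric with the same ending laminations, whose injectivity radius is uniformly bounded below outside the Margulis tube of $\theta_0$. Let $\ell+i\alpha_0$ be the complex length of $\theta_0$ and $R\to\infty$ the radius of this tube. The boundary torus is uniformly bilipschitz to a fixed one. So its area $2\pi\ell\sinh R\cosh R$ and the squared length $\ell^2\cosh^2R+\alpha_0^2\sinh^2R$ of the meridian of $\mathsf K$ are both $\asymp1$. Hence $|\alpha_0|\asymp\sqrt\ell$, and $B\tw\mathbf N$ is of type II. We fix the surgery coefficient so large that Proposition \ref{surgery} applies, for every monodromy that is trivial on $\theta_0$.\\

\textit{Step 4: admissibility.} Let $P_i$ be obtained from $P'$ by the same surgery on $\phi^i(\mathsf K)$. Thus
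\[
P_i=\mathcal H\cup_{\phi^i}B\cup_{\phi^{-i}}O .
\]
Killing $\theta_0$ in $\pi_1P_i$ gives $\pi_1P'/\langle\!\langle\phi^i(\mathsf K)\rangle\!\rangle$. Since $\phi^i(\mathsf K)$ has class $z$, condition (A1) holds.

The exterior $P_i^\circ$ is also the exterior in $P'$ of a link whose components form a basis of $H_1(P')$. Excision and duality give (A2). The resulting isomorphism $H_1(\partial P')\cong\bigoplus_jH_1(T_j)$ respects the intersection forms. It does not depend on $i$, because the homological relations between the boundary components of the exterior of $\phi^i(\mathsf K)$ in $S\times[0,1]$ depend only on $z$ and on the framing.

Symplectic isomorphisms are induced by diffeomorphisms. So there is $f:\Sigma\to\partial P'$ that takes $\Lambda_0$ to $H_1(T_0)$, $\mu$ to $\mu_0$, and $\Lambda_c$ to $\bigoplus_{c(j)=c}H_1(T_j)$. Attach the collar $C$ to $P_i$ by $f\circ\psi^i$. Since $\psi$ acts trivially on homology, (A3) follows from Proposition \ref{lattice}. By Theorem \ref{sphere}, $M^\sharp(P_i)\cong S^n$ for all $i$.\\

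\textit{Step 5: the gluing.} Reflect $P_i$ in its faces. The result is glued from $\widetilde C$ and copies of $O$, $B$ and $\mathcal H$ as in (H3), the only compressible boundaries being those of the copies of $\mathcal H$. So for large $i$ the manifolds $P_i$ are hyperbolic with right-angled totally geodesic faces, and they have uniformly bounded geometry.

By (H2), their limits based in $C$, $B$ and $\mathcal H$ are the manifolds of Steps 1, 3 and 2. (For $\mathcal H$ the identification is in the given isotopy class, because the homotopically trivial mapping classes of a handlebody act freely on the Masur domain.) In particular the link $\theta_0,\dots,\theta_q$ is isotopic to the corresponding geodesic link. Along a subsequence the monodromies on the three pieces are constant.

Lemma \ref{gluing}, applied to $P_i\tw\mathbf N$, gives a regular family on $M^\sharp(P_i)$. By Lemma \ref{einstein} it contains a metric with $\Ric=-2g$. This metric is close to the split metric along necks whose lengths tend to infinity, so its volume tends to infinity with $i$.
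\end{proof}

\section{Outlook for the remaining dimensions}\label{outlook}

Three-dimensional factors enter our construction in two ways. For the base $P$ we need the freedom to prescribe homology and short geodesics independently. For the fibres, we need an orientation-reversing involution whose fixed set has codimension three and lies in the thin part, so that together with a reflection it can be resolved by $\AH$. This is why we reach only multiples of three.

The proof of Theorem \ref{sphere} uses little about the fibres beyond Lemma \ref{D}. It would therefore be interesting to find a negative Einstein homology four-sphere or five-sphere with analogous properties, and to see whether one such additional factor gives negative Einstein metrics on all spheres of sufficiently large dimension.

\appendix
\section{Index and nullity of the Schwarzschild metric}\label{app}

Here we prove Lemma \ref{schlemma}. Put $d=n-2$, so that $d=4$ or $d\geq7$, and let $w=r^{-d-1}$, so that $f/r^2=r^{-2}-w$. The sectional curvatures of (\ref{sch}) are $\frac12d(d-1)w$ for the $(\tau,r)$-plane, $-\frac12(d-1)w$ for mixed planes, and $w$ for planes tangent to the sphere. Write $g_{\Sch}=g_1+g_2$, with $g_1$ the metric of the $(\tau,r)$-plane, and let $e$ be the unit tensor proportional to $\frac12g_1-\frac1dg_2$. Decompose
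\[
h=ue+h_{12}+h',
\]
where $h_{12}$ is the mixed block. Then $2\mathring R$ acts on $e$ by $\kappa w$, where $\kappa=(d-1)(d+2)$. It acts on $h_{12}$ by $(d-1)w$, and it is non-positive on $h'$. The decomposition is parallel along the $(\tau,r)$-planes. The derivatives of $e$ along an orthonormal frame of the sphere are mutually orthogonal mixed tensors of squared norm $\frac{d+2}{d}f/r^2$.

Writing a function $y$ as $r^{-a}$ times another function gives, for every $a$, the Hardy inequality
\begin{equation}\label{hardy}
\int f(\partial_ry)^2\geq\int\big(a(d-1-a)r^{-2}+a^2w\big)y^2,
\end{equation}
with equality for $y=r^{-a}$ if $2a>d-1$.

Of the derivatives of $h$ along the sphere we keep only the $e$-component. The inequality $|\xi-\xi'|^2\geq\frac{d-1}{d+1}|\xi|^2-\frac{d-1}2|\xi'|^2$ shows that they contribute at least
\[
\frac{d-1}{d+1}|d_Su|^2-\frac{(d-1)(d+2)}{2d}\,\frac f{r^2}\,|h_{12}|^2 .
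\]
For $d\geq4$ the last coefficient is at most $\frac14(d-1)^2$. So (\ref{hardy}) for $|h_{12}|$, with $a=\frac12(d-1)$, absorbs both this term and the curvature term of $h_{12}$, and leaves a positive multiple of $w|h_{12}|^2$. Therefore
\begin{equation}\label{scalarform}
Q(h)\geq Q_0(u):=\int f(\partial_ru)^2+f^{-1}(\partial_\tau u)^2+\frac{d-1}{d+1}|d_Su|^2-\kappa wu^2,
\end{equation}
with strict inequality unless $h=ue$.

Decompose $u$ into Fourier modes in $\tau$ and spherical harmonics. Apply (\ref{hardy}) with $a=\sqrt\kappa>d$. The first and last terms of $Q_0$ are then together at least $-b\int r^{-2}u^2$, where
\[
b=(d-1)(d+2-a)<2(d-1).
\]
We distinguish three cases:
\begin{itemize}
\item For harmonics of degree at least two the eigenvalue is at least $2(d+1)$. The third term is at least $2(d-1)\int r^{-2}u^2$, so $Q_0>0$.
\item For non-zero Fourier modes the second term is at least $\frac14(d-1)^2\int f^{-1}u^2$. We have
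\[
\max\frac f{r^2}=\frac{d-1}{d+1}\Big(\frac2{d+1}\Big)^{2/(d-1)}\leq\frac{d-1}8
\]
for $d=4$ and for $d\geq7$. So again $Q_0>0$.
\item There remain $1+(d+1)$ radial functions, from the $\tau$-independent harmonics of degrees zero and one. With $x=r^{1-d}$, the eigenvalue problem for $\int f(\partial_ru)^2$ relative to $(d-1)^2\int wu^2$ is $-x((1-x)u_x)_x=\varkappa u$. It has the eigenfunctions $x$ and $x-\frac32x^2$, with $\varkappa=1$ and $\varkappa=4$. The latter has one zero in $(0,1)$, so it is the second eigenfunction. Since $4(d-1)^2>\kappa$, the form $Q_0$ is positive on a hyperplane in each of these modes.
\end{itemize}
Hence $Q$ is positive definite on a subspace of codimension $d+2$. The tensors $z_v$ span a subspace of the kernel of dimension $d+1$. Finally, for $a=d+\frac12$,
\[
Q(r^{-a}e)=\int\Big(\big(a(d-1-a)+d+2\big)r^{-2}+\big(a^2-d(d+2)\big)w\Big)r^{-2a}<0,
\]
because the two coefficients are $\frac54-\frac d2$ and $\frac14-d$. So the index is one and the nullity is $d+1=n-1$.\qed

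\end{document}
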